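\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{nono-theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\ES}{\mathfrak{S}}
\newcommand{\MM}{\mathsf{M}}
\newcommand{\poch}[1]{(#1)_\infty}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}

\begin{document}

\title[Monodromy of dynamical difference equations]{Monodromy of the trigonometric dynamical difference equations for quantum loop algebras and the elliptic dynamical Weyl group}
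\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the monodromy of the trigonometric dynamical difference equations of Etingof and Varchenko, for every simple Lie algebra and every finite dimensional representation of its quantum loop algebra. It is given by an elliptic dynamical Weyl group, which we construct by a closed formula in the currents of the elliptic quantum group.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main result}
Let $\g$ be a complex simple Lie algebra with Weyl group $W$, and let $V$ be a finite dimensional representation of the \emph{quantum loop algebra} $U_qL\g$. Etingof and Varchenko \cite{EV} attached to $V$ a compatible system of difference equations, the \emph{trigonometric dynamical difference equations}. The unknown is a $V$-valued function of a point $z$ of the adjoint torus, and the shifts multiply $z$ by powers of a step $p$. Balagovi\'c \cite{Ba} proved that this system degenerates to the trigonometric Casimir connection of the Yangian, and pointed to the computation of its monodromy as an open problem.

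For $0<|p|<1$ the monodromy is understood in the sense of Birkhoff. Each Weyl chamber is an asymptotic zone with its own canonical solution, and the problem is to find the \emph{connection matrices} between these solutions. The canonical solutions are infinite products of noncommuting operators, with one factor for each hyperplane of the affine Weyl group crossed on the way to infinity.

Gautam and Toledano Laredo \cite{GTL2} showed that the \emph{elliptic quantum group} of $\g$ also acts on $V$. We use its currents to define elliptic analogues $\ee_i^{(j)},\ff_i^{(j)}$ of the divided powers of the Chevalley generators, and we express all connection matrices through them (see Theorem \ref{main} and Corollary \ref{braid}).

\begin{nono-theorem}
Let $q$ not be a root of unity, and let $p$ lie outside a countable set. The connection matrix across the $i$-th wall of the dominant chamber depends only on the coordinate $z=z_i$. On vectors of $h_i$-weight $m$ it equals
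$$\ES_i(z)=\sum_{j}(-1)^jq_i^{m-j}\,\frac{\theta(zq_i^{-m})}{\theta(zq_i^{-m-2j})}\cdot
\frac{\theta(tq_i^{m+2j})\,\theta(tzq_i^{-m-2j}\Lambda_i)}{\theta(tz)\,\theta(t\Lambda_i)}\Big(\ff_i^{(m+j)}\ee_i^{(j)}\Big).$$
The connection matrix for any $w\in W$ is the product of the $\ES_i$ along a reduced word of $w$. The operators $\ES_i$ satisfy the dynamical braid relations, and this remains true for integrable representations in category $\mathcal O$ when $\g$ is any symmetrizable Kac--Moody algebra.
\end{nono-theorem}

Here $\theta$ is the theta function of $\CC^\times/p^{\ZZ}$, the operator $\Lambda_i$ comes from the lattice part of the affine braid group, and $t$ is a free parameter on which the sum does not depend. We call the family $\ES_i$ the \emph{elliptic dynamical Weyl group}. At $p=0$ it becomes the dynamical Weyl group of \cite{EV}, and at $p=0$, $z=\infty$ it becomes Lusztig's braid group action.

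The heart of the proof is Proposition \ref{resonance}. It says that, at resonant values of $z$, the canonical solution conjugates the ordinary divided powers into the elliptic ones.

\subsection{The context}
The theorem supplies the last line of the following table.
\begin{center}
\begin{tabular}{l|l|l}
equations & coefficients & monodromy\\ \hline
Casimir & $U\g$ & quantum Weyl group of $U_q\g$ \cite{TL2}\\
trigonometric Casimir & $Y_\hbar\g$ & quantum Weyl group of $U_qL\g$ (conjectured in \cite{TL1})\\
trigonometric dynamical difference & $U_qL\g$ & elliptic dynamical Weyl group
\end{tabular}
\end{center}
For the second line in the case $\g=\mathfrak{sl}_2$, see \cite{GTL1}. We use neither of the first two lines.

The closest earlier work is geometric. If $\g$ is simply laced and $V$ is the equivariant K-theory of Nakajima quiver varieties, the dynamical equations are the quantum difference equations of Okounkov and Smirnov \cite{OS}. Their monodromy was described in terms of elliptic stable envelopes by Aganagic and Okounkov \cite{AO,O}. Zhu \cite{Z} recently asked for a counterpart of this description for algebraically defined equations. Our theorem gives one for the equations of \cite{EV}. It covers the non-simply-laced types and arbitrary modules, including those which are neither semisimple nor tensor products. To our knowledge, the formula for $\ES_i$ is new even for $\mathfrak{sl}_2$.

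Several ingredients come from elsewhere. The reduction of connection matrices to rank one follows the treatment of the quantum affine KZ equations by Cherednik and Stokman \cite{Ch,St}. The partial fraction expansion of the trigonometric dynamical Weyl group is due to Dalipi and Felder \cite{DF}. Our elliptic divided powers are modelled on the products of screening operators of Jimbo, Lashkevich, Miwa and Pugai \cite{JLMP}. The idea of controlling the dynamical equations by the commuting qKZ equations appears in \cite{AO}. A free parameter like $t$ occurs in Rosengren's formula for the elliptic domain wall partition function \cite{R}.

\subsection{The roadmap of the paper}
Section 2 sets up notation. Section 3 recalls the dynamical difference equations and defines their connection matrices. Section 4 introduces the elliptic divided powers and the operators $\ES_i$. Section 5 states the main theorem and derives the braid relations from it. The proof occupies Section 6.

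\section{Preliminaries}

Let $\g$ have rank $\ell$, simple roots $\alpha_i$, simple coroots $h_i=\alpha_i^\vee$, Cartan matrix $a_{ik}=\alpha_k(h_i)$ and symmetrizing integers $d_i$. Write $Q$ for the root lattice, $P^\vee$ for the coweight lattice, $\omega_i^\vee$ for the fundamental coweights, and $\rho^\vee=\sum_i\omega_i^\vee$.

Fix $q\in\CC^\times$, not a root of unity, and put $q_i=q^{d_i}$. \emph{In formulas concerning a single index $i$ we often drop that index, and write $q$ for $q_i$.} Put $[k]=(q^k-q^{-k})/(q-q^{-1})$ and $A^{(k)}=A^k/[k]!$. Divided powers with negative exponent are zero. For $|p|<1$ let
$$\poch{x}=\prod_{k\ge0}(1-p^kx),\qquad \theta(x)=\poch{x}\poch{p/x},\qquad\text{so that}\quad \theta(px)=\theta(1/x)=-x^{-1}\theta(x).$$
We call $p$ \emph{generic} if it avoids a countable set, which may depend on $q$ and on the representation.

For $z\in\mathbb T=\Hom(Q,\CC^\times)$, write $z^\alpha$ for its value on $\alpha$, and $z_i=z^{\alpha_i}$. For affine roots put $z^{\alpha+k\delta}=p^kz^\alpha$. The extended affine Weyl group $W^{ext}=W\ltimes P^\vee$ acts on $\mathbb T$ by $(wz)^\beta=z^{w^{-1}\beta}$. The translation $t^\mu$ sends $z$ to $p^\mu z$, where $(p^\mu z)^\alpha=p^{\langle\alpha,\mu\rangle}z^\alpha$. In the notation of \cite{Ba}, $z_i=q_i^{2\lambda(h_i)}$ and $p=q^{2\kappa}$.

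\section{Quantum loop algebras and the trigonometric dynamical difference equations}

\subsection{Quantum loop algebra, the loop presentation}
We use the presentation of $U=U_qL\g$ in \cite[\S3.1]{Ba}, with currents
$$E_i(x)=\sum_{k\in\ZZ}E_{i,k}x^{-k},\quad F_i(x)=\sum_{k\in\ZZ}F_{i,k}x^{-k},\quad
\psi_i^\pm(x)=K_i^{\pm1}\exp\Big(\pm(q_i-q_i^{-1})\sum_{r\ge1}H_{i,\pm r}x^{\mp r}\Big).$$
The operator $\mathrm{ad}\,H_{i,r}$ multiplies $E_k(x)$ by $[ra_{ik}]_{q_i}x^r/r$, and $F_k(x)$ by the negative of this. The currents with index $i$ generate a quotient $U_i$ of $U_{q_i}L\mathfrak{sl}_2$, in which
\begin{equation}\label{rel}
\begin{gathered}
(x-q^{2}y)E(x)E(y)=(q^{2}x-y)E(y)E(x),\qquad (x-q^{-2}y)F(x)F(y)=(q^{-2}x-y)F(y)F(x),\\
[E(x),F(y)]=\delta(x/y)\,\frac{\psi^+(x)-\psi^-(x)}{q-q^{-1}},\qquad\delta(x)=\sum_{k\in\ZZ}x^k .
\end{gathered}
\end{equation}
We abbreviate $E=E_0$ and $F=F_0$.

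Let $V=\bigoplus_\nu V[\nu]$ be a finite dimensional $U$-module of type 1, and $U_V$ the image of $U$ in $\End V$. It contains the projections onto weight spaces. When $i$ is fixed, $V[m]$ denotes the space of vectors of $h_i$-weight $m$.

The characteristic polynomial of $\mathrm{ad}\,H_{i,1}$ shows that there is a polynomial $P_i$, with $P_i(0)\ne0$, such that $P_i(x)E_i(x)=P_i(x)F_i(x)=0$ on $V$. Take $P_i$ minimal and let $\Sigma_i$ be its set of roots. By \eqref{rel}, $\psi_i^\pm$ are the expansions at $\infty$ and $0$ of one rational function $\psi_i$, with poles in $\Sigma_i$.

Let $f$ be holomorphic near $\Sigma_i$, possibly operator valued. We write $\oint f(x)E_i(x)$ for the constant term of $\tilde f(x)E_i(x)$, where $\tilde f$ is any Laurent polynomial congruent to $f$ modulo $P_i$. We use the same notation for $F_i$.

\subsection{Quantum Weyl group}\label{qW}
Let $v$ be a highest weight vector of weight $n$ for the subalgebra generated by $E_i,F_i,K_i^{\pm1}$. The operator $S_i$ is defined by
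$$S_i\,F^{(r)}v=(-1)^rq^{(n-r)(r+1)}F^{(n-r)}v .$$
Thus $(-1)^{h_i}S_i$ is Lusztig's operator $T''_{i,1}$ \cite[Ch.~5]{L}, and $SES^{-1}=-FK$. Conjugation by $(-1)^{h_i}S_i$ gives the automorphism $T_i$ of $U$. Together with the affine reflection and the diagram automorphisms, these define an action $T_w$ of the extended affine braid group. Write $T_\mu$ for the action of its lattice element $\mu\in P^\vee$.

Let $\tau_\mu$ be the automorphism of $U$ which fixes all $\psi_i^\pm$ and sends
$$E_i(x)\mapsto x^{\langle\alpha_i,\mu\rangle}E_i(x),\qquad F_i(x)\mapsto x^{-\langle\alpha_i,\mu\rangle}F_i(x).$$
Put $\tau_i=\tau_{\omega_i^\vee}$. We need two facts from \cite{Be}.
\begin{itemize}
\item $T_{\omega_i^\vee}^{-1}$ is $\tau_i$ followed by multiplication of $E_i(x)$ and $F_i(x)$ by a sign $o(i)$.
\item $T_i^{-1}T_{\omega_i^\vee}T_i^{-1}=T_{s_i\omega_i^\vee}$.
\end{itemize}

\subsection{Lattice operators}
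\begin{lemma}\label{D}
There are commuting weight preserving operators $D_i$ on $V$ such that $\tau_i(A)=D_i^{-1}AD_i$ for all $A\in U$. In particular, $\tau_\mu$ acts on $U_V$.
\end{lemma}
\begin{proof}
The matrices $([ra_{ik}]_{q_i})$ are invertible for $r\ne0$, since $q$ is not a root of unity. So for every polynomial $g$ with $g(0)=0$ there is a linear combination $H$ of the $H_{k,r}$ such that $\mathrm{ad}\,H$ multiplies $E_k(x)$ by $\delta_{ik}g(x)$ and $F_k(x)$ by $-\delta_{ik}g(x)$. Choose $g$ with $e^{g(x)}\equiv x$ modulo $P_i$, and put $D_i=e^{-H}$.
\end{proof}

We say that an invertible weight preserving operator has \emph{degree} $\mu$ if it has the form $\chi L$, where $\chi$ is a scalar on each weight space and $L^{-1}AL=\tau_\mu(A)$ for all $A\in U_V$. Define
\begin{equation}\label{Lambda}
\LL_i=(-1)^{h_i}S_i\,\tau_i(S_i),\qquad \Lambda_i(A)=\LL_i\,\tau_i(A)\quad(A\in U_V).
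\end{equation}
Since $T_iT_{\omega_i^\vee}^{-1}T_iT_{\omega_i^\vee}=T_{\alpha_i^\vee}$, the operator $\LL_i$ has degree $\alpha_i^\vee$. It therefore commutes with all $H_{k,r}$, hence with the $D_k$, and so it is fixed by every $\tau_\mu$. An explicit expression for this lattice operator in terms of $\psi_i$ is given in \cite{GTL3}; we will not need it.

\subsection{Dynamical Weyl group}
The rank one operators of \cite{EV}, in the normalization of \cite[\S3.9]{Ba}, are $\A(z)=S\,B(z)$, where
$$B(z)|_{V[m]}=\sum_{k\ge0}\frac{(q-q^{-1})^kq^{k(k-1)/2}z^k}{[k]!\,\prod_{s=1}^k(1-zq^{m+2s})}F^kE^k .$$
Let $v$ be a highest weight vector of weight $m+2r$. The $q$-Vandermonde summation gives
\begin{equation}\label{eig}
B(z)F^{(r)}v=\prod_{s=1}^r\frac{1-zq^{-m-2s}}{1-zq^{m+2s}}\;F^{(r)}v .
\end{equation}
So $B(z)$ is regular and invertible at $z=0$ and $z=\infty$. Substituting \eqref{eig} also gives, on $V[m]$,
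\begin{equation}\label{unit}
B(z)S=\frac{1-zq^{-m}}{1-zq^m}\A(z),\qquad \A(1/z)\A(z)=c_m(z):=(-q)^m\frac{z-q^{-m}}{z-q^m}.
\end{equation}

\begin{lemma}[cf.\ \cite{DF}]\label{partial}
On $V[m]$,
$$\A(z)=\sum_{j\ge0}(-1)^jq^{m+j}\frac{1-zq^m}{1-zq^{m+2j}}\,F^{(m+j)}E^{(j)}.$$
\end{lemma}
\begin{proof}
By \eqref{eig}, the function $\A(z)F^{(r)}v/(1-zq^m)$ vanishes at infinity and has only simple poles. In its partial fraction expansion, the coefficient of $(1-zq^{m+2j})^{-1}$, for $0\le j\le r$, is
$$(-1)^jq^{m+j}\,\frac{[m+j+1]\cdots[m+j+r]}{[j]!\,[r-j]!}\,F^{(m+r)}v=(-1)^jq^{m+j}F^{(m+j)}E^{(j)}F^{(r)}v.\qedhere$$
\end{proof}

Let $w=\pi s_{i_1}\cdots s_{i_r}\in W^{ext}$ be a reduced expression, with $\pi$ of length zero. Put $\beta_k=s_{i_r}\cdots s_{i_{k+1}}\alpha_{i_k}$ and
$$\BB_w(z)=\prod_{k=1}^rT_{i_r}^{-1}\cdots T_{i_{k+1}}^{-1}\big(B_{i_k}(z^{\beta_k})\big),$$
with $k$ increasing from left to right. For $w\in W$ put $\A_w(z)=\A_{i_1}(z^{\beta_1})\cdots\A_{i_r}(z^{\beta_r})$. By \cite{EV}, neither operator depends on the reduced expression. Consequently
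\begin{equation}\label{cocycle}
\BB_{ww'}(z)=T_{w'}^{-1}\big(\BB_w(w'z)\big)\,\BB_{w'}(z)\qquad\text{if }l(ww')=l(w)+l(w').
\end{equation}
For dominant $\mu$ write $\BB_\mu=\BB_{t^\mu}$. In this case the $\beta_k$ are the roots $\alpha+k\delta$ with $\alpha>0$ and $0\le k<\langle\alpha,\mu\rangle$. In particular $\BB_\mu(z)=1$ at $z_1=\dots=z_\ell=0$.

\subsection{Trigonometric dynamical difference equations}
Let $L_1,\dots,L_\ell$ be commuting operators of degrees $\omega_1^\vee,\dots,\omega_\ell^\vee$. The trigonometric dynamical difference equations are
\begin{equation}\label{DDE}
\varphi(p^{\omega_i^\vee}z)=L_i\,\BB_{\omega_i^\vee}(z)\,\varphi(z),\qquad i=1,\dots,\ell .
\end{equation}
In \cite{EV,Ba}, $L_i$ is a particular such operator, namely the product of $\Pi_i^q$ and a quantum Weyl group operator. The spectral parameters of those papers are absorbed here into $V$. Our results hold for every choice of the $L_i$.

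\subsection{Canonical solutions and connection matrices}
\begin{lemma}\label{Y}
For generic $p$ there is a unique power series $Y(z)$ in $z_1,\dots,z_\ell$, with weight preserving coefficients in $U_V$, such that $Y(0)=1$ and
\begin{equation}\label{Yeq}
\tau_i\big(Y(p^{\omega_i^\vee}z)\big)=\BB_{\omega_i^\vee}(z)\,Y(z),\qquad i=1,\dots,\ell .
\end{equation}
It is a meromorphic function of $(p,z)\in\{|p|<1\}\times\CC^\ell$. For small $p$ it is the convergent ordered product $\prod_{k\ge0}\tau_{\rho^\vee}^k\big(\BB_{\rho^\vee}(p^{k\rho^\vee}z)\big)^{-1}$.
\end{lemma}
\begin{proof}
Consider first the single equation
$$Y(z)=\BB_{\rho^\vee}(z)^{-1}\tau_{\rho^\vee}\big(Y(p^{\rho^\vee}z)\big).$$
Its coefficients of degree $d$ are found recursively by inverting $1-p^d\tau_{\rho^\vee}$. So they are unique and rational in $p$. The right hand side is a contraction on functions on a small polydisc which vanish to high order at $0$, locally uniformly in $|p|<1$. This gives convergence and meromorphic dependence on $p$, and the equation continues $Y$ to $\CC^\ell$. For small $p$, iteration gives the product formula.

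By \eqref{cocycle}, $\BB_{\omega_i^\vee}(z)^{-1}\tau_i(Y(p^{\omega_i^\vee}z))$ solves the same equation, so it equals $Y$.
\end{proof}

Thus $Y(z)\prod_iL_i^{\log z_i/\log p}$ is a fundamental solution of \eqref{DDE}.

For $w\in W$, let $0_w$ be the point at infinity of $\mathbb T$ at which the local coordinates $(wz)_1,\dots,(wz)_\ell$ vanish. The coefficients of \eqref{DDE} and the operator $\A_w$ are regular and invertible there. A \emph{canonical solution at $0_w$} is a fundamental solution of the form
$$Y_w(z)\prod_i(L_i^w)^{\log z_i/\log p},$$
where the $L_i^w$ are commuting constant operators, and $Y_w$ is meromorphic on $\mathbb T$ and holomorphic at $0_w$. We normalize it by $Y_w(0_w)=\A_w(0_w)^{-1}$. For generic $p$ such a solution is unique, by the recursion above applied to the shift by $w^{-1}\rho^\vee$. The \emph{connection matrices} are
$$M_w(z)=Y_w(z)^{-1}Y(z).$$
Up to the explicit exponential factors, the ratio of the canonical solutions at $0_{w'}$ and $0_w$ is $M_{w'}M_w^{-1}$. So the $M_w$ contain the whole monodromy.

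\section{Elliptic quantum groups and the elliptic dynamical Weyl group}

\subsection{Elliptic currents}
We call $p$ \emph{admissible} for $V$ if no nonzero power of $q$ lies in $p^\ZZ$, and $\Sigma_i\cap p^k\Sigma_i=\emptyset$ for all $i$ and all $k\ge1$. Generic $p$ are admissible. Fix $i$, and put
\begin{gather*}
G^+(x)=\prod_{k\ge1}K\psi(p^kx),\qquad G^-(x)=\prod_{k\ge1}K^{-1}\psi(p^{-k}x),\\
\ee(x)=\frac{\poch{p}}{\poch{pq^2}}\,G^+(x)E(x),\qquad \ff(x)=\frac{\poch{p}}{\poch{pq^{-2}}}\,F(x)G^-(x).
\end{gather*}
The functions $G^\pm$ are holomorphic near $\Sigma_i$, so $\ee(x)$ and $\ff(x)$ can be integrated against holomorphic functions. For $c\in\ZZ$ and a generic auxiliary point $y$, let
$$\vartheta_c(x)=q^{-c}\,\frac{\theta(q^{2c}x)}{\theta(x)},\qquad \ee[c]=\oint\vartheta_c(x/y)\,\ee(x),\qquad \ff[c]=\oint\vartheta_c(x/y)\,\ff(x).$$
Up to normalization, these are the half-currents through which the elliptic quantum group acts on $V$ in \cite{GTL2}, taken at integral values of the dynamical parameter. The dressing of the currents by $G^\pm$ goes back to \cite{JKOS}.

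\subsection{Elliptic divided powers}
Let $\{k\}=q^{1-k}\theta(q^{2k})/\theta(q^2)$ and $\{j\}!=\{1\}\cdots\{j\}$. Define
$$\ee^{(j)}=\frac{\ee[1-j]\,\ee[3-j]\cdots\ee[j-1]}{\{j\}!},\qquad
\ff^{(j)}=\frac{\ff[j-1]\,\ff[j-3]\cdots\ff[1-j]}{\{j\}!}.$$
We will see that these operators do not depend on $y$.

\subsection{The operators $\ES_i$}
\begin{definition}
For $\nu$ with $\nu(h_i)=m$, the operator $\ES_i(z):V[\nu]\to V[s_i\nu]$ is
\begin{equation}\label{S}
\ES_i(z)=\sum_{j\ge\max(0,-m)}(-1)^jq^{m-j}\,\frac{\theta(zq^{-m})}{\theta(zq^{-m-2j})}\cdot
\frac{\theta(tq^{m+2j})\,\theta(tzq^{-m-2j}\Lambda_i)}{\theta(tz)\,\theta(t\Lambda_i)}\Big(\ff_i^{(m+j)}\ee_i^{(j)}\Big).
\end{equation}
Here $q=q_i$, and $t\in\CC^\times$ is generic. Functions of the invertible operator $\Lambda_i$ from \eqref{Lambda} are defined by holomorphic functional calculus.
\end{definition}

The sum is finite, and it depends only on the restriction of $V$ to $U_i$.

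\section{The main theorem}

\subsection{Statement}
\begin{theorem}\label{main}
Let $V$ be a finite dimensional $U_qL\g$-module of type 1, and let $p$ be generic.
\begin{enumerate}
\item The operators $\ES_i(z)$ do not depend on $t$ or $y$.
\item The equations \eqref{DDE} have a canonical solution at $0_w$ for every $w\in W$.
\item If $w=s_{i_1}\cdots s_{i_r}$ is reduced and $\beta_k=s_{i_r}\cdots s_{i_{k+1}}\alpha_{i_k}$, then
$$M_w(z)=\ES_{i_1}(z^{\beta_1})\cdots\ES_{i_r}(z^{\beta_r}).$$
\item On vectors of $h_i$-weight $m$,
$$\ES_i(1/z)\,\ES_i(z)=(-q_i)^m\,\frac{\theta(zq_i^{-m})}{\theta(zq_i^m)}.$$
\end{enumerate}
\end{theorem}

\subsection{The elliptic dynamical Weyl group}
The loop presentation defines $U_qL\g$ for any symmetrizable Kac--Moody algebra $\g$, and the construction of \cite{GTL2} applies in that generality. The theorem has the following consequence for the resulting representations of elliptic quantum groups.

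\begin{corollary}\label{braid}
Let $\g$ be a symmetrizable Kac--Moody algebra, $V$ an integrable $U_qL\g$-module in category $\mathcal O$, and $p$ admissible for $V$. Then the operators
$$(s_i\star\varphi)(z)=\ES_i(z_i^{-1})\,\varphi(s_iz)$$
define an action of the braid group of $\g$ on $V$-valued meromorphic functions on $\mathbb T$. After a rescaling of the $\ES_i$ by scalar functions on weight spaces, this becomes an action of $W$.
\end{corollary}
\begin{proof}
Let $J$ be a subdiagram of finite type, with root lattice $Q_J$. Each space $\bigoplus_{\beta\in Q_J}V[\nu+\beta]$ is a finite dimensional module over the currents indexed by $J$. Taking $J=\{i\}$ shows that $\ES_i$ is defined; admissibility is understood on these summands.

A braid relation involves a finite type subdiagram with two vertices. If they are not joined, the two operators lie in commuting subalgebras. If they are joined, then for generic $p$ both sides of the relation equal $M_{w_0}$ for that subdiagram, by Theorem \ref{main}(3). The relation extends to admissible $p$ by continuity.

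Finally, for $m<0$, divide $\ES_i$ on vectors of $h_i$-weight $m$ by the scalar in Theorem \ref{main}(4). Then $s_i\star s_i\star=1$. The braid relations persist, because the product of the rescaling factors along a reduced word depends only on the set $\{\beta_k\}$.
\end{proof}

\begin{remark}
Take $\g=\mathfrak{sl}_2$ and $V=\CC^2(a_1)\otimes\CC^2(a_2)$, and put $a=a_1/a_2$. In a suitable rescaling of the basis $\xi_{\{1\}},\xi_{\{2\}}$ of Section \ref{model}, formula \eqref{S} on $V[0]$ reads
$$\ES(z)=\frac1{\theta(zq^{-2})}\begin{pmatrix}\theta(q^{-2})\theta(za)/\theta(a)&-q^{-1}\theta(z)\vartheta_1(1/a)\\ -q^{-1}\theta(z)\vartheta_1(a)&\theta(q^{-2})\theta(z/a)/\theta(1/a)\end{pmatrix}.$$
This is the nontrivial block of Felder's elliptic R-matrix \cite{F}, with $z$ as the spectral parameter and $a$ as the dynamical one.
\end{remark}

\section{Proof of the main theorem}

All the identities to be proved are between meromorphic functions of $p$ in the unit disc. We may therefore assume that $p$ is small.

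\subsection{Reduction to rank one}
On vectors of $h_i$-weight $m$, define
\begin{equation}\label{Mdef}
\MM_i(z)=\gamma_m(z_i)\,Y(s_iz)^{-1}\A_i(z_i)\,Y(z),\qquad \gamma_m(x)=\frac{\poch{q_i^m/x}}{\poch{q_i^{-m}/x}} .
\end{equation}

\begin{lemma}\label{reduction}
$\MM_i(z)$ depends only on $z_i$. It does not change if $Y$ is replaced by the rank one solution for $U_i$,
\begin{equation}\label{Y1}
Y(z)=B(z)^{-1}\,\tau\big(B(pz)\big)^{-1}\,\tau^2\big(B(p^2z)\big)^{-1}\cdots .
\end{equation}
\end{lemma}
\begin{proof}
Let $k\ne i$. Then $s_it^{\omega_k^\vee}=t^{\omega_k^\vee}s_i$, and the lengths add on both sides. Since $\tau_k$ fixes $U_i$, formula \eqref{cocycle} gives
$$\BB_{\omega_k^\vee}(s_iz)\,\A_i(z_i)=\A_i(z_i)\,\BB_{\omega_k^\vee}(z).$$
By \eqref{Yeq} it follows that $\tau_k(\MM_i(p^{\omega_k^\vee}z))=\MM_i(z)$.

For generic fixed $z_i$, the function $\MM_i$ is holomorphic near the point where all the other coordinates vanish. Its Taylor coefficients of degree $d$ in $z_k$ are killed by $1-p^d\tau_k$. As $p$ is small, they vanish for $d>0$. So we may set $z_k=0$ for all $k\neq i$.

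The element $t^{\omega_i^\vee}$ has a reduced expression ending in $s_i$, and each of its other roots $\beta$ involves some $\alpha_k$ with $k\ne i$. Hence $\BB_{\omega_i^\vee}$ restricts to $B_i(z_i)$. The $i$-th equation \eqref{Yeq} becomes $\tau(Y(pz))=B(z)Y(z)$, whose solution is \eqref{Y1}.
\end{proof}

We write $\MM_i(z_i)$ from now on.

\subsection{Quasi-periodicity and the canonical solutions}
\begin{lemma}\label{period}
On $V[m]$,
$$\Lambda\big(\MM(pz)\big)=q^m\MM(z),\qquad \MM(1/z)\MM(z)=(-q)^m\,\frac{\theta(zq^{-m})}{\theta(zq^m)}.$$
\end{lemma}
\begin{proof}
Let $N(z)=Y(1/z)^{-1}SB(z)Y(z)$, so that $\MM=\gamma_mN$. We have $Y(1/pz)=B(1/pz)^{-1}\tau(Y(1/z))$. By \eqref{unit}, $B(1/pz)SB(pz)=c_m(pz)S^{-1}$. Therefore
$$\tau\big(N(pz)\big)=c_m(pz)\,\tau^2\big(Y(1/z)\big)^{-1}\tau(S)^{-1}B(z)Y(z).$$
The operator $S\tau(S)$ has degree $\alpha_i^\vee$, so $\tau^2(Y)=(S\tau(S))^{-1}\,Y\,S\tau(S)$. This gives
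$$S\tau(S)\,\tau\big(N(pz)\big)=c_m(pz)N(z).$$
The first identity now follows from $c_m(pz)\gamma_m(pz)=(-q)^m\gamma_m(z)$. For the second, the left hand side equals $\gamma_{-m}(1/z)\gamma_m(z)c_m(z)$ by \eqref{unit}, and this is the stated ratio.
\end{proof}

\begin{proposition}\label{zones}
The canonical solution at $0_w$ exists, and $M_w(z)=\MM_{i_1}(z^{\beta_1})\cdots\MM_{i_r}(z^{\beta_r})$.
\end{proposition}
\begin{proof}
Let $M(z)$ denote this product, and put $Y_w=YM^{-1}$. By \eqref{Mdef} the product telescopes:
$$Y_w(z)=\gamma(z)^{-1}\A_w(z)^{-1}Y(wz).$$
Here $\gamma$ is, on each weight space, a product of scalar functions $\gamma_{m_k}(z^{\beta_k})$. All $z^{-\beta_k}$ vanish at $0_w$. So $Y_w$ is holomorphic there, with value $\A_w(0_w)^{-1}$.

By Lemma \ref{period}, and since $\tau_k$ fixes $U_i$ for $k\neq i$,
$$\MM_i\big((p^\mu z)_i\big)=\big(q_i^{h_i}\LL_i\big)^{-\langle\alpha_i,\mu\rangle}\,\tau_\mu^{-1}\big(\MM_i(z_i)\big).$$
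So for each operator $L$ of degree $\mu$ there is an operator $L'$, of degree $\mu-\langle\alpha_i,\mu\rangle\alpha_i^\vee=s_i\mu$, with $\MM_i((p^\mu z)_i)=L'\MM_i(z_i)L^{-1}$. Applying this to the factors of $M$ from right to left, we find constant operators $L_k^w$ with
$$M(p^{\omega_k^\vee}z)=L_k^wM(z)L_k^{-1}.$$
They commute because the $L_k$ do. Hence $Y_w(p^{\omega_k^\vee}z)L_k^w=L_k\BB_{\omega_k^\vee}(z)Y_w(z)$, as required.
\end{proof}

It remains to show that $\MM=\ES$. From now on $U=U_qL\mathfrak{sl}_2$, and $Y$ is given by \eqref{Y1}.

\subsection{The modules $V_a$}\label{model}
Let
$$\zeta(x,y)=\frac{qx-q^{-1}y}{x-y}.$$
For distinct $a_1,\dots,a_n\in\CC^\times$, let $V_a$ have a basis $\xi_I$ indexed by the subsets $I\subseteq\{1,\dots,n\}$. Give $\xi_I$ the weight $n-2|I|$, and put
\begin{equation}\label{Va}
\begin{gathered}
E(x)\xi_I=\sum_{s\in I}\delta(x/a_s)\prod_{l\notin I}\zeta(a_s,a_l)\;\xi_{I\setminus s},\qquad
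F(x)\xi_I=\sum_{s\notin I}\delta(x/a_s)\prod_{l\in I}\zeta(a_l,a_s)\;\xi_{I\cup s},\\
\psi(x)\xi_I=\prod_{l\notin I}\zeta(x,a_l)\prod_{l\in I}\zeta(a_l,x)\;\xi_I .
\end{gathered}
\end{equation}
These standard formulas define a $U$-module, and they are symmetric in the $a_l$. The automorphism $\tau$ multiplies the $(J,I)$ entry of an operator by $a_I/a_J$, where $a_I=\prod_{l\in I}a_l$. For $n=1$ we write $\CC^2(a)$, with basis $v_+=\xi_\emptyset$ and $v_-=\xi_{\{1\}}$.

We use the Chevalley generators
$$e_1=E_0,\quad f_1=F_0,\quad e_0=K^{-1}F_1,\quad f_0=E_{-1}K,$$
which correspond to the sign $o=-1$. The coproduct is $\Delta e_i=e_i\otimes1+K_i\otimes e_i$, $\Delta f_i=f_i\otimes K_i^{-1}+1\otimes f_i$. Thus
\begin{equation}\label{coprod}
\begin{aligned}
\Delta E_0&=E_0\otimes1+K\otimes E_0,&\Delta E_{-1}&=E_{-1}\otimes1+K^{-1}\otimes E_{-1},\\
\Delta F_0&=F_0\otimes K^{-1}+1\otimes F_0,&\Delta F_1&=F_1\otimes K+1\otimes F_1 .
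\end{aligned}
\end{equation}
Let $v_I\in(\CC^2)^{\otimes n}$ be the basis vector with $v_-$ exactly in the positions belonging to $I$. The next lemma is a case of the twist of \cite{KT}. We prove it in order to fix the normalization.

\begin{lemma}\label{twist}
For generic $a$ there is an isomorphism $V_a\cong\CC^2(a_1)\otimes\dots\otimes\CC^2(a_n)$ under which the coefficient of $v_I$ in $\xi_I$ is
$$N_I=\prod_{s\in I,\ l\notin I,\ s<l}\zeta(a_s,a_l).$$
\end{lemma}
\begin{proof}
Put $u=a_n$ and $a'=(a_1,\dots,a_{n-1})$. Identify $V_a$ with $V_{a'}\otimes\CC^2$ as a vector space, by
$$\xi_I\mapsto\prod_{s\in I}\zeta(a_s,u)\,\xi_I\otimes v_+,\qquad \xi_{I\cup n}\mapsto\xi_I\otimes v_-\qquad(n\notin I).$$
Then \eqref{Va} becomes
\begin{align*}
E_k(v\otimes v_+)&=E_kv\otimes v_+,& F_k(v\otimes v_+)&=\textstyle\oint x^k\zeta(x,u)F(x)v\otimes v_++u^kv\otimes v_-,\\
E_k(v\otimes v_-)&=E_kv\otimes v_-+u^k\psi(u)v\otimes v_+,& F_k(v\otimes v_-)&=\textstyle\oint x^k\zeta(u,x)F(x)v\otimes v_- .
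\end{align*}
Let $\chi(x)=(q-q^{-1})x/(u-x)$ and $\Xi=\oint\chi(x)F(x)$. We claim that the map
$$v\otimes v_+\mapsto v\otimes v_+,\qquad v\otimes v_-\mapsto v\otimes v_-+\Xi v\otimes v_+$$
intertwines this action with \eqref{coprod}.

For $E_0$ and $E_{-1}$ this amounts to $[E_0,\Xi]=\psi(u)-K$ and $u[E_{-1},\Xi]=\psi(u)-K^{-1}$. Both follow from \eqref{rel} on expanding in $u^{-1}$. For $F_0$ and $F_1$ it amounts to the scalar identities
$$\zeta(x,u)+\chi=q^{-1},\quad x\zeta(x,u)+u\chi=qx,\quad \zeta(u,x)-\chi=q,\quad x\zeta(u,x)-u\chi=q^{-1}x,$$
together with
$$\Xi\oint\zeta(u,x)F(x)=q^{-1}F_0\,\Xi,\qquad \Xi\oint x\zeta(u,x)F(x)=qF_1\,\Xi .$$
In each of the last two, the difference of the two sides is the integral of $(qx_1-q^{-1}x_2)F(x_1)F(x_2)$ against a symmetric function. It vanishes, since that expression is antisymmetric by \eqref{rel}. The lemma follows by induction on $n$.
\end{proof}

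We next show that the modules $V_a$ detect elements of $U$. Let $A\in U$ have weight $2j\ge0$, and let it act on vectors of a fixed weight $m$. Using the relations, write $A=\sum_rA_r$, where $A_r$ is a linear combination of products
$$F_{l_1}\cdots F_{l_r}\;h\;E_{k_1}\cdots E_{k_{r+j}},\qquad l_1\le\dots\le l_r,\quad k_1\ge\dots\ge k_{r+j},$$
and $h$ is a monomial in the $H_k$, $k\neq0$. To such a product we attach the \emph{symbol}
$$\Sym\Big(y_1^{l_1}\cdots y_r^{l_r}\prod_{b<c}\zeta(y_c,y_b)\Big)\cdot h\cdot\Sym\Big(x_1^{k_1}\cdots x_{r+j}^{k_{r+j}}\prod_{b<c}\zeta(x_b,x_c)\Big),$$
where $\Sym$ is the sum over all permutations of the variables. The two sums are nonzero multiples of Hall--Littlewood Laurent polynomials \cite[Ch.~III]{M}. So the symbols of different products are linearly independent. Let $\phi_r(y;H;x)$ be the symbol of $A_r$. The symbol of $E^{(j)}$ is $1$.

\begin{lemma}\label{symbol}
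Let $r$ be maximal with $\phi_r\ne0$. Suppose that $\xi_I$ has weight $m$, $|I\setminus J|=r+j$ and $|J\setminus I|=r$. Then the $(J,I)$ entry of $A$ on $V_a$ is
\begin{equation}\label{entry}
\phi_r\big((a_s)_{s\in J\setminus I};\,H|_{\xi_{I\cap J}};\,(a_s)_{s\in I\setminus J}\big)
\prod_{s\in I\setminus J,\ l\notin I}\zeta(a_s,a_l)\prod_{s\in J\setminus I,\ l\in I\cap J}\zeta(a_l,a_s).
\end{equation}
The first factor is a Laurent polynomial in $a$. For large $n$, the values substituted for the finitely many variables of $\phi_r$ are algebraically independent. In particular, if $A$ vanishes on $V_a[m]$ for all $n$ and generic $a$, then it vanishes on $V[m]$ for every $V$.
\end{lemma}
\begin{proof}
The terms $A_{r'}$ with $r'<r$ remove too few elements from $I$ to contribute. In $A_r$, the $E$'s must remove exactly $I\setminus J$ and the $F$'s must add exactly $J\setminus I$. Summing over the orders in which they do so gives \eqref{entry}.

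The eigenvalue of $H_k$ on $\xi_{I\cap J}$ is
$$\frac{[k]}{k}\Big(q^{-k}\sum_{l\notin I\cap J}a_l^k-q^k\sum_{l\in I\cap J}a_l^k\Big).$$
It involves the $k$-th power sum of the variables $a_l$, $l\notin I\cup J$, whose number grows with $n$. Finitely many power sums with distinct nonzero exponents, in sufficiently many variables, are algebraically independent, because their Jacobian is a nonzero alternant.
\end{proof}

\subsection{Elliptic divided powers on $V_a$}
\begin{lemma}\label{ediv}
On $V_a$,
\begin{equation}\label{eformula}
\ee^{(j)}\xi_I=\sum_{J\subseteq I,\ |I\setminus J|=j}\ \prod_{s\in I\setminus J}\Bigg(\prod_{l\notin I}q^{-1}\frac{\poch{q^2a_s/a_l}}{\poch{a_s/a_l}}\prod_{l\in J}\frac{\poch{pq^{-2}a_s/a_l}}{\poch{pa_s/a_l}}\Bigg)\xi_J .
\end{equation}
On every $V$, the operator $\ee^{(j)}$ is independent of $y$. Its Taylor coefficients in $p$ are given by elements of $U$ which do not depend on $V$.
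\end{lemma}
\begin{proof}
By \eqref{Va}, $\ee(x)\xi_I$ is the right hand side of \eqref{eformula} for $j=1$, with $\delta(x/a_s)$ inserted in the term $J=I\setminus s$.

Now apply $\ee(x_1)\cdots\ee(x_j)$. Each pair $b<c$ contributes the additional factor
$$q^{-1}\frac{\poch{q^2x_b/x_c}\poch{pq^{-2}x_c/x_b}}{\poch{x_b/x_c}\poch{px_c/x_b}}=\vartheta_1(x_b/x_c).$$
So \eqref{eformula} follows from the identity (cf.\ \cite{JLMP})
$$\Sym\Big(\prod_{b<c}\vartheta_1(x_b/x_c)\prod_{b=1}^j\vartheta_{2b-1-j}(x_b/y)\Big)=\{j\}!\,.$$
To prove it, note that $\vartheta_c(px)=q^{-2c}\vartheta_c(x)$, so the left hand side is elliptic in each $x_b$. By symmetry it has no poles on the diagonals. It therefore has at most one simple pole in each variable, and is constant. At $x_b=q^{-2b}x$ only the identity permutation contributes, because $\vartheta_1(q^{-2})=0$. There the first product equals $\{j\}!$ and the second equals $1$.

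Finally, expand $\ee^{(j)}$ in powers of $p$, and then in powers of $y^{-1}$. Each coefficient is an element of $U$ which does not depend on $V$. Those which multiply a nonzero power of $y$ vanish on all $V_a$, by \eqref{eformula}. By Lemma \ref{symbol} they vanish on all $V$.
\end{proof}

\subsection{Rotation of the tensor factors}
For any module $V$, define $R_z:V\otimes\CC^2\to\CC^2\otimes V$ by
$$R_z(v\otimes v_+)=v_+\otimes v,\qquad R_z(v\otimes v_-)=z\,v_-\otimes v .$$
Write $R_z=R^++zR^-$. The last assertion of the next lemma is a form of the compatibility of the dynamical and qKZ equations \cite{EV}.

\begin{lemma}\label{rot}
Let $m'=m+2j$. Then
\begin{equation}\label{EFrot}
E^{(j)}R_{q^{m'}}=q^jR_{q^m}E^{(j)}\ \text{ in weight }m,\qquad
F^{(j)}R_{q^{-m}}=q^jR_{q^{-m'}}F^{(j)}\ \text{ in weight }m' .
\end{equation}
Moreover, $\A(z)R_{1/z}=z^{-1}R_z\A(z)$.
\end{lemma}
\begin{proof}
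From \eqref{coprod} we obtain the following formulas, in total weight $m$ for $E^{(j)}$ and $m'$ for $F^{(j)}$:
\begin{align*}
E^{(j)}(v\otimes v_+)&=E^{(j)}v\otimes v_+,& E^{(j)}(v\otimes v_-)&=E^{(j)}v\otimes v_-+q^{m+j}E^{(j-1)}v\otimes v_+,\\
E^{(j)}(v_+\otimes v)&=q^jv_+\otimes E^{(j)}v,& E^{(j)}(v_-\otimes v)&=q^{-j}v_-\otimes E^{(j)}v+v_+\otimes E^{(j-1)}v,\\
F^{(j)}(v\otimes v_-)&=q^jF^{(j)}v\otimes v_-,& F^{(j)}(v\otimes v_+)&=q^{-j}F^{(j)}v\otimes v_++F^{(j-1)}v\otimes v_-,\\
F^{(j)}(v_-\otimes v)&=v_-\otimes F^{(j)}v,& F^{(j)}(v_+\otimes v)&=v_+\otimes F^{(j)}v+q^{j-m'}v_-\otimes F^{(j-1)}v .
\end{align*}
They give \eqref{EFrot}.

Now consider the rational function
$$\frac{\A(z)R_{1/z}-z^{-1}R_z\A(z)}{1-zq^m}$$
in weight $m$. It vanishes at infinity. By Lemma \ref{partial}, its residue at $z=q^{-m'}$ is a multiple of
$$F^{(m+j)}E^{(j)}R_{q^{m'}}-q^{m'}R_{q^{-m'}}F^{(m+j)}E^{(j)},$$
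which is zero by \eqref{EFrot}.

The only other possible pole is a simple one at $0$, with residue $SR^--R^+S$. On a tensor product, $S$ acts as $(S\otimes S)(1+\sum_{k\ge1}b_kF^k\otimes E^k)$ for some scalars $b_k$ \cite[5.3.4]{L}. Since $S$ exchanges the lines $\CC v_+$ and $\CC v_-$, both $SR^-$ and $R^+S$ kill $v\otimes v_+$ and send $v\otimes v_-$ to $Sv_-\otimes Sv$. So the function is zero.
\end{proof}

Single out any one index, call it $*$, and put $u=a_*$. We indicate the value of $a_*$ as an argument, keeping the other $a_l$ fixed. By Lemma \ref{twist}, realize $V_a(u)$ as a tensor product with $\CC^2(u)$ in the last position. Realize $V_a(u/p)$ with $\CC^2(u/p)$ in the first position, and the other factors in the same order. Then $R_z$ maps $V_a(u)$ to $V_a(u/p)$.

\begin{lemma}\label{C}
The operator $C(z)=Y(z;u/p)^{-1}R_{1/z}\,Y(z;u)$ is diagonal in the bases $\xi_I$, with entries
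$$C_I(z)=\prod_{l\in I}\zeta(a_l,u)\quad(*\notin I),\qquad C_I(z)=z^{-1}\prod_{l\notin I}\zeta(u/p,a_l)^{-1}\quad(*\in I).$$
\end{lemma}
\begin{proof}
We may assume that $p$ and the $a_l$ are multiplicatively independent. On $\CC^2(a)$ put $\Pi v_+=qa\,v_-$ and $\Pi v_-=v_+$, and let $\Pi$ act on tensor products factor by factor. Conjugation by $\Pi$ exchanges $e_0,f_0$ with $e_1,f_1$.

Hence conjugation by $L=\Pi S$ is $T_{\omega^\vee}$. By Section \ref{qW}, $L$ commutes with $\psi$ and $L^{-1}E(x)L=-xE(x)$. Also $L\xi_\emptyset=q^n\xi_\emptyset$. Therefore
$$L\xi_I=q^n(-1)^{|I|}a_I\,\xi_I,\qquad Y(pz)L=\Pi\A(z)Y(z).$$

Directly from the definitions, $\Pi R_z=zR_{1/pz}\Pi$ as maps $V_a(u)\to V_a(u/p)$. With Lemma \ref{rot} this gives $\Pi\A(z)R_{1/z}=R_{1/pz}\Pi\A(z)$. Hence
$$C(pz)=L(u/p)\,C(z)\,L(u)^{-1}.$$
So the coefficient of $z^k$ in the $(J,I)$ entry of $C$ vanishes unless $p^k=a_J(u/p)/a_I(u)$. This forces $J=I$, with $k=-1$ if $*\in I$ and $k=0$ otherwise.

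The coefficient of $z^{-1}$ in $C(z)$ is $R^-$. The value of $C(z)^{-1}$ at $z=0$ is the map which sends $v_+\otimes v$ to $v\otimes v_+$ and kills $v_-\otimes v$. Compare the coefficients of $v_I$, using the first fact if $*\in I$ and the second if $*\notin I$. In both cases we find $C_I=z^kN_I/N_I'$, where $N_I$ and $N'_I$ are the constants of Lemma \ref{twist} for $V_a(u)$ and $V_a(u/p)$. This is the stated formula.
\end{proof}

\subsection{Resonances}
Put
$$Y^+(z)=B(z)Y(z)=\tau\big(B(pz)\big)^{-1}\tau^2\big(B(p^2z)\big)^{-1}\cdots .$$
For fixed $z$ it is holomorphic in $p$ near $0$. On a given weight space, its Taylor coefficients in $p$ are elements of $U$ which do not depend on $V$.

\begin{proposition}\label{resonance}
Let $j\ge0$ and $m'=m+2j$. For every finite dimensional module $V$,
\begin{align}
Y^+(q^m)^{-1}\,E^{(j)}\,Y^+(q^{m'})&=\frac{\poch{pq^{2j}}}{\poch{p}}\,\ee^{(j)}&&\text{on }V[m],\label{resE}\\
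Y^+(q^{-m'})^{-1}\,F^{(j)}\,Y^+(q^{-m})&=\frac{\poch{pq^{-2j}}}{\poch{p}}\,\ff^{(j)}&&\text{on }V[m'].\label{resF}
\end{align}
\end{proposition}
\begin{proof}
Let $X$ and $X'$ be the left and right hand sides of \eqref{resE}, and put $Z=X-X'$. By Lemma \ref{ediv}, $Z=\sum_dp^dZ_d$ with $Z_d\in U$ independent of $V$.

\emph{Step 1: a difference equation.} We claim that the entries of $Z$ on $V_a$ satisfy
\begin{equation}\label{Zeq}
Z_{JI}(u/p)=\lambda_{JI}\,Z_{JI}(u),\qquad\lambda_{JI}=q^{-j}\,\frac{C_J(q^m)}{C_I(q^{m'})}.
\end{equation}

We first specify the domain. Use the coordinates $u$ and $u'=p/u$. The entries of $E$ and $F$ are rational in $a_*$ and regular at $0$ and $\infty$. So both for $a_*=u$ and for $a_*=u/p=1/u'$, the entries of $\tau^k(B(p^kz))-1$ are holomorphic near $(u,u')=(0,0)$, and bounded by $(\mathrm{const}\cdot\max(|u|,|u'|))^k$. Hence $X_{JI}(u)$ and $X_{JI}(u/p)$ are holomorphic near the origin. The same holds for $X'$, by \eqref{eformula}. The function $\lambda_{JI}$ is holomorphic and nonzero there.

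Since $SY^+=\A Y$, Lemmas \ref{rot} and \ref{C} give
$$SY^+(z;u/p)\,C(z)=z^{-1}R_z\,SY^+(z;u).$$
On weight $-m$ we have $SE^{(j)}S^{-1}=\varkappa F^{(j)}$, for a scalar $\varkappa$ depending only on $m$ and $j$. Thus
$$X=\varkappa\,\big(SY^+(q^m)\big)^{-1}F^{(j)}\,SY^+(q^{m'}).$$
By \eqref{EFrot}, $F^{(j)}R_{q^{m'}}=q^jR_{q^m}F^{(j)}$ in weight $-m$. Combining the three identities,
$$X(u/p)\,C(q^{m'})=q^{j-m'+m}\,C(q^m)\,X(u).$$
This is \eqref{Zeq} for $X$.

The entry $X'_{JI}$ vanishes unless $J\subseteq I$. In that case, by \eqref{eformula}, replacing $u$ by $u/p$ multiplies it by
\begin{align*}
&q^{-j}\prod_{s\in I\setminus J}\zeta(a_s,u)^{-1}&&\text{if }*\notin I,\\
&q^{j}\prod_{s\in I\setminus J}\zeta(u/p,a_s)^{-1}&&\text{if }*\in J,\\
&q^{n-|I|-|J|}\prod_{l\notin I}\zeta(u/p,a_l)\prod_{l\in J}\zeta(a_l,u)&&\text{if }*\in I\setminus J .
\end{align*}
Each of these equals $\lambda_{JI}$; in the last case use $m'-j=n-|I|-|J|$. This proves \eqref{Zeq}.

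\emph{Step 2: the lowest coefficient is bounded.} Suppose that $Z\ne0$ on some $V[m]$. Let $d$ be minimal such that $A=Z_d$ is nonzero on some $V[m]$.

As a function of $(u,u')$, the entry $Z_{JI}(u)$ is divisible by $u'^{\,d}$, and $Z_{JI}(u/p)$ is divisible by $u^d$. By \eqref{Zeq}, both are divisible by $(uu')^d=p^d$. After this division, the first restricts to $A_{JI}(u)$ on the line $u'=0$. The second restricts to $A_{JI}(1/u')$ on the line $u=0$. Therefore $A_{JI}$ is regular at $a_*=0$ and $a_*=\infty$, and
\begin{equation}\label{limits}
A_{JI}|_{a_*=\infty}=\lambda_{JI}(0,0)\,A_{JI}|_{a_*=0}.
\end{equation}
This holds for every choice of the index $*$.

\emph{Step 3: the lowest coefficient is a multiple of $E^{(j)}$.} Apply Lemma \ref{symbol} to $A$, with $n$ large. The $\zeta$-factors in \eqref{entry} have finite nonzero limits as any one $a_l$ tends to $0$ or $\infty$. By Step 2, the Laurent polynomial in \eqref{entry} is bounded in each variable, hence constant. So $\phi_r$ is a nonzero constant.

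Now take $*\notin I\cup J$. The entry \eqref{entry} depends on $u$ only through $\prod_{s\in I\setminus J}\zeta(a_s,u)$. The ratio of its values at $\infty$ and $0$ is thus $q^{-2(r+j)}$. On the other hand,
$$\lambda_{JI}(0,0)=q^{-j+|J|-|I|}=q^{-2j}.$$
By \eqref{limits}, and since $q$ is not a root of unity, $r=0$. Hence $A=cE^{(j)}$ on vectors of weight $m$, with $c\ne0$.

\emph{Step 4: one module on which $Z$ vanishes.} Take $n=m+2r$ with $r\ge j$ large, and $a_l=q^{2l}$. Let $I_k=\{n-k+1,\dots,n\}$. Since $\zeta(a_l,a_{l+1})=0$, the vectors $\xi_I$ with $I\notin\{I_0,\dots,I_n\}$ span a submodule of $V_a$. In the quotient,
$$E\xi_{I_k}=[n-k+1]\,\xi_{I_{k-1}},\qquad F\xi_{I_k}=[k+1]\,\xi_{I_{k+1}}.$$
Its weight spaces are one dimensional, so $\tau$ fixes $B(z)$ there.

Write $f_k=\poch{pq^{2k}}$. By \eqref{eig}, on the vector $\xi_{I_r}$ of weight $m$,
$$X=\prod_{s=1}^r\frac{f_{m+j+s}}{f_{j-s}}\prod_{s=1}^{r-j}\frac{f_{-j-s}}{f_{m+j+s}}\;E^{(j)} .$$
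In \eqref{eformula} the products over $l$ telescope, and we get
$$X'=\frac{f_j}{f_0}\prod_{s=1}^j\frac{f_{n-r+s}\,f_{s-r-1}}{f_s\,f_{s-j-1}}\;E^{(j)} .$$
Both scalars are equal to
$$\prod_{k=n-r+1}^{n-r+j}f_k\ \prod_{k=-r}^{-j-1}f_k\ \Big/\prod_{k=j-r}^{j-1}f_k .$$
So $Z\xi_{I_r}=0$ in the quotient, while $E^{(j)}\xi_{I_r}\ne0$. This contradicts Step 3 and proves \eqref{resE}.

\emph{Step 5: the second identity.} The assignment
$$E_k\mapsto F_{-k},\qquad F_k\mapsto E_{-k},\qquad\psi^\pm(x)\mapsto\psi^\mp(1/x)$$
is a linear anti-isomorphism $U_{q^{-1}}L\mathfrak{sl}_2\to U_qL\mathfrak{sl}_2$. It makes $V^*$ a module over the first algebra, with the same weights.

By \eqref{eig}, it takes $\tau^k(B(z))$ to $\tau^k(B(z))^{-1}$, and so it takes $Y^+(z)$ to $Y^+(z)^{-1}$. It takes $\ee(x)$ to $\ff(1/x)$. We have $\vartheta_{-c}(1/x)=\vartheta_c(x)$, and $\{k\}$ is invariant under $q\mapsto q^{-1}$. Hence it takes $\ee^{(j)}$ to $\ff^{(j)}$, with $y$ replaced by $1/y$. So \eqref{resF} is the transpose of \eqref{resE} for $V^*$. In particular $\ff^{(j)}$ is also independent of $y$.
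\end{proof}

\subsection{Proof of Theorem \ref{main}}
By Proposition \ref{zones} and Lemma \ref{period}, it is enough to prove that $\MM(z)=\ES(z)$ in rank one, for all generic $t$. On $V[m]$ put
$$\Phi(z)=\frac{\theta(tz)}{\theta(zq^{-m})}\,\MM(z).$$
Lemma \ref{period} gives
\begin{equation}\label{Phiper}
\Phi(pz)=(t\Lambda)^{-1}\Phi(z).
\end{equation}

Substitute $Y=B^{-1}Y^+$ in \eqref{Mdef}. By \eqref{unit} and Lemma \ref{partial},
$$\Phi(z)=\frac{\theta(tz)}{\poch{pzq^{-m}}\poch{pq^{-m}/z}}\sum_{j}\frac{(-1)^jq^{m-j}}{1-zq^{-m-2j}}\;Y^+(1/z)^{-1}F^{(m+j)}E^{(j)}\,Y^+(z).$$
Since $p$ is small, the only poles of $\Phi$ in the fundamental annulus $|p|^{1/2}\le|z|\le|p|^{-1/2}$ are the simple poles at $z=q^{m'}$, where $m'=m+2j$.

At such a point, insert $Y^+(q^m)Y^+(q^m)^{-1}$ between $F^{(m+j)}$ and $E^{(j)}$. Apply \eqref{resE}, and apply \eqref{resF} with $(m,j)$ replaced by $(-m,m+j)$. We obtain
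$$Y^+(q^{-m'})^{-1}F^{(m+j)}E^{(j)}\,Y^+(q^{m'})=\frac{\poch{pq^{-2m-2j}}\poch{pq^{2j}}}{\poch{p}^2}\;\ff^{(m+j)}\ee^{(j)} .$$
The numerator cancels the denominator of the prefactor of $\Phi$. So the polar part of $\Phi$ at $z=q^{m'}$ is
$$\frac{(-1)^jq^{m-j}\,\theta(tq^{m'})}{(1-zq^{-m'})\,\poch{p}^2}\;\ff^{(m+j)}\ee^{(j)} .$$

The function
$$\widetilde\Phi(z)=\sum_j(-1)^jq^{m-j}\,\theta(tq^{m+2j})\,\frac{\theta(tzq^{-m-2j}\Lambda)}{\theta(zq^{-m-2j})\,\theta(t\Lambda)}\Big(\ff^{(m+j)}\ee^{(j)}\Big)$$
has the same polar parts in the annulus, and it also satisfies \eqref{Phiper}. Hence $\Phi-\widetilde\Phi$ is holomorphic on $\CC^\times$, and its $k$-th Laurent coefficient is killed by $1-p^kt\Lambda$. For generic $t$ all these operators are invertible, so $\Phi=\widetilde\Phi$. Multiplying by $\theta(zq^{-m})/\theta(tz)$ gives $\MM(z)=\ES(z)$. As $\MM$ involves neither $t$ nor $y$, all four statements of the theorem follow. \qed

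\end{document}
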